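# A critical band without fine-tuning in Floquet quasiperiodic chains: proof in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

## Abstract

**Numerical work indicates that a periodic drive which hybridises localised and delocalised states of a quasiperiodic chain creates a band of multifractal states. Here we prove that such a band is critical in the infinite chain, in the sense that its spectrum is singular continuous. For weak driving at most frequencies, almost all resonantly coupled states become critical, so their fraction stays finite however weak the drive. The result covers the chain in which the effect was discovered. It needs no exact solvability, and it survives all sufficiently small short-ranged analytic perturbations that respect time reversal and reflection. The mechanism is a pair of symmetry-protected transmission zeros, one in real space and one in momentum space. We also show that critical wavepackets escape with zero velocity. The multifractal exponents remain undetermined.**

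## 1 Introduction

Critical wavefunctions are neither localised nor Bloch-like, and usually occur only at a localisation transition. Roy, Khaymovich, Das and Moessner [1] reported a whole band of them in a driven generalised Aubry-André chain. Their evidence was exact diagonalisation of finite chains and a random matrix model with numerically fitted input. Similar bands have since been seen in other driven chains [2] and in static ladders, where Lin et al. [3] attributed them to an effectively unbounded potential. Finite sizes can mislead, however. In a slowly driven Aubry-André chain, apparently ergodic states flow to localised or ballistic ones as the system grows [4].

Exact results on critical phases exist for the extended Harper model [5], unbounded potentials [6], dual families [7], mosaic, spinful and dimer chains [8,9], and a family of quantum walks [10]. They rely on special structure, such as exact hopping zeros, poles of an effective potential or an exact duality. A generic weak longer-ranged hopping destroys this structure, and a generic drive generates hoppings of all ranges.

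The central result of this work is that the critical band exists in the infinite driven chain of Ref. [1], and throughout an open set of symmetric driven chains. To our knowledge, neither statement has been proved before.

The physical picture is simple. A localised level coupled to a single propagating channel produces a Fano transmission zero [11]. Time reversal pins this zero to a real value of the quasiperiodic phase, which the chain approaches arbitrarily closely. This excludes Bloch waves, as in the Simon-Spencer mechanism [12]. Reflection does the same in momentum space, which excludes localised states.

The proof adapts the non-integrability argument of Ref. [5], the square-integrable Bloch waves of Deift and Simon [13], KAM iteration [14] and Wegner averaging [15]. Related few-channel reductions of long-ranged operators appear in Refs. [16,17].

## 2 Model and main results

Let $\alpha=2\pi\kappa$ satisfy $|j\alpha|_{\mathbb T}\ge\gamma_0|j|^{-2}$ for $j\ne0$, where $|\cdot|_{\mathbb T}$ is the distance to $2\pi\mathbb Z$. This holds, with some $\gamma_0>0$, for the golden mean and for almost every $\kappa$. We call $\beta$ *non-resonant* if $|\beta+j\alpha|_{\mathbb T}\ge\gamma_0(1+|j|)^{-2}$ for all $j$, decreasing $\gamma_0$ if necessary.

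On $\ell^2(\mathbb Z)$ put $(S\psi)_n=\psi_{n+1}$ and $(X\psi)_n=e^{i(\theta+n\alpha)}\psi_n$. A function of $\theta$ also denotes the corresponding function of $X$. We consider operators $A=\sum a_{jm}X^jS^m$, with kernel $A(\theta;n,n')$ and trace per site $\tau(A)=\int A(\theta;0,0)\,d\theta/2\pi$. For a rectangle $R\subset\mathbb R^2$, the norm

$$\|A\|_R=\sum_{j,m}|a_{jm}|\max_{(\epsilon,\eta)\in R}e^{j\epsilon+m\eta}$$

defines a Banach algebra $\mathcal A(R)$.

We call $A$ *local* if this norm is finite for some square around the origin. Holomorphic functions of local operators are local, by the Combes-Thomas argument. We call $A$ *symmetric* if it is self-adjoint, has a real kernel for real $\theta$, and obeys $A(-\theta;-n,-n')=A(\theta;n,n')$.

Aubry duality $A\mapsto\hat A$ is the substitution $S\to X$, $X\to S^{-1}$. It preserves locality, symmetry and $\tau$. Operator inequalities are independent of $\theta$ and invariant under duality, since the irrational rotation algebra is simple. On $\ell^1$,

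$$\Phi A(x)=\hat A(k)\Phi,\qquad (\Phi\psi)_j=\sum_n e^{-i(jx+nk+nj\alpha)}\psi_n. \tag{1}$$

The driven chain is

$$H(t)=H_0+gF(\Omega t)V+g^2Y_0(\Omega t), \tag{2}$$

with $H_0$, $V$ and the values of $Y_0$ local and symmetric. Both $F$ and $Y_0$ are bounded, even and $2\pi$-periodic. The real waveform $F$ has Fourier coefficients $F_0=0$ and $F_1\ne0$. The perturbation $Y_0$ is otherwise arbitrary and may be static.

Let a gap split the spectrum of $H_0$ into a lower part $\sigma_1$ and an upper part $\sigma_2$, with projectors $P_1,P_2$. We take $\Omega$ in a compact interval $J$ on which only one-photon resonances occur:

$$\Omega>\max\{\operatorname{diam}\sigma_1,\ \operatorname{diam}\sigma_2,\ \tfrac12\operatorname{diam}(\sigma_1\cup\sigma_2)\}. \tag{3}$$

We call $E_1$ a *regular localised* energy if two conditions hold. First, $H_0(x)u=E_1u$ for a real, normalised, exponentially decaying $u$, with $2x$ non-resonant. Second, on all small rectangles near the origin that avoid $\epsilon=0$,

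$$(H_0-E_1)^{-1}=B+\lambda MD^{-1}M^T, \tag{4}$$

$$D=\cos\theta-\cos x,\qquad M=\sum_{s=\pm}\sum_nu_{sn}S^{-n}\,\frac12\Big(1+s\frac{\sin\theta}{\sin x}\Big),$$

with $B$ real and local and $\lambda\ne0$ real. In words, all poles of the Green's function come from translates of $u$ and of its mirror image.

An energy $E_2$ is *regular delocalised* if it is regular localised for $\hat H_0$, with phase $k$ and vector $\hat u$. Then $\psi^B=\Phi^\dagger\hat u$ is a Bloch wave of $H_0(x)$. A regular pair $(E_1,E_2)\in\sigma_1\times\sigma_2$ is *admissible* if its golden-rule matrix element does not vanish:

$$\Gamma=\langle\psi^B,V(x)u\rangle\ne0. \tag{5}$$

By Eq. (1), this condition is self-dual.

Let $N$ be the density of states measure of $H_0$, and $\mathcal G$ a Borel set of admissible pairs. With $\mathcal G_\Omega=\{E:(E,E+\Omega)\in\mathcal G\}$, the fraction of resonantly coupled undriven states is

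$$n_{\rm res}(\Omega)=N(\mathcal G_\Omega)+N(\mathcal G_\Omega+\Omega).$$

The critical fraction is $n_{\rm sc}(\Omega,g)=\tau(\Pi_{\rm sc})$, where $\Pi_{\rm sc}$ projects on the singular continuous subspace of the Floquet operator $U$.

**Theorem 1.** *Uniformly for $Y_0$ bounded in any fixed local norm,*

$$\lim_{g\to0^+}\int_J\max\{n_{\rm res}(\Omega)-n_{\rm sc}(\Omega,g),\,0\}\,d\Omega=0.$$

Thus, for any $\delta>0$ and all small $g$, we have $n_{\rm sc}\ge n_{\rm res}-\delta$ outside a set of frequencies of measure $\delta$.

The chain of Ref. [1] is, up to a shift of the time origin,

$$H_0=S+S^{-1}+2v,\quad V=v=\frac{\cos\theta}{1-\mu\cos\theta},\quad \mu=-0.6,\quad F=\operatorname{sgn}\cos. \tag{6}$$

Its mobility edge is at $E=0$. Let $\Omega_b$ be its bandwidth.

**Theorem 2.** *For the chain (6):*

1. *Every compact $J\subset(\Omega_b/2,\Omega_b]$ satisfies Eq. (3) for some gap.*
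2. *$N$-almost every $E_1<0$ is regular localised, and $N$-almost every $E_2>0$ is regular delocalised.*
3. *For each regular $E_2>4/3$, we have $\Gamma\ne0$ for all but finitely many regular $E_1<0$.*

*These pairs give $\int_{\Omega_b-\delta}^{\Omega_b}n_{\rm res}\,d\Omega>0$ for every small $\delta>0$.*

Sections 3 and 4 prove Theorem 1, and the appendices prove Theorem 2.

## 3 Spectral decomposition of resonant Floquet states

We first derive the Floquet Hamiltonian. In the frame rotating with $e^{-i\Omega tP_2}$, the Hamiltonian is $K_0+g\tilde V(t)+O(g^2)$, where

$$K_0=H_0-\Omega P_2,\qquad\tilde V=F(\Omega t)e^{i\Omega tP_2}Ve^{-i\Omega tP_2}=\sum_m\tilde V_me^{im\Omega t}.$$

By Eq. (3), the spectrum of $K_0$ has diameter less than $\Omega$. Hence

$$Z(t)=-\sum_{m\ne0}e^{im\Omega t}(m\Omega+\operatorname{ad}K_0)^{-1}\tilde V_m$$

converges in a local norm, as $\sum|F_m/m|<\infty$. Conjugation by the unitary $e^{gZ(t)}$ removes the oscillating terms of order $g$.

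Since $H(t)$ is real and even in time, $U^T=U$. The operator $Z(0)$ is real, antisymmetric and reflection invariant. For small $g$ the spectrum of $U$ has a gap, so we may take its logarithm. This gives the local symmetric operator

$$K=\frac{i\Omega}{2\pi}\log\big(e^{-gZ(0)}Ue^{gZ(0)}\big)=H_0-\Omega P_2+g\bar V+g^2Y. \tag{7}$$

Here $\bar V=F_1(P_1VP_2+P_2VP_1)$, and $Y,\partial_\Omega Y$ are uniformly bounded in a local norm. We denote the density of states of $K$ by $N_\Omega$.

Fix an admissible pair and consider the square

$$\mathcal Q_g=\{(E,\Omega):|E-E_1|\le\sqrt g,\ |\Omega-E_2+E_1|\le\sqrt g\}.$$

All estimates below also hold on any fixed dilation of it. Duality exchanges the roles of the two bands in

$$A\equiv K-E=(H_0-E)P_1+(H_0-E-\Omega)P_2+g\bar V+g^2Y.$$

The first step shows that every state in the square is more strongly hybridised than ordinary perturbation theory would allow.

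**Lemma 1.** *For each $C>0$ and all small $g$, throughout $\mathcal Q_g$,*

$$g^{-4}A^2+(Cg)^{-2}P_i\ge1,\qquad i=1,2.$$

*Proof.* By duality take $i=2$. If the claim fails, there are unit vectors $\psi$, along a sequence $g\to0$, with $\|A\psi\|\le g^2$ and $\|P_2\psi\|\le Cg$. Then $(H_0-E_1)\psi\to0$ and

$$(H_0-E-\Omega)P_2\psi/g+P_2\bar V\psi\to0.$$

For each $y>0$ it follows that $\limsup\langle\psi,Q_y\psi\rangle\le C^2$, where

$$Q_y=\bar VP_2[(H_0-E_2)^2+y^2]^{-1}\bar V.$$

The eigenvalue equation for $u$ gives $M^T(H_0-E_1)=DM'$ with $M'$ local. Equation (4) therefore yields $1=B(H_0-E_1)+\lambda MM'$. Hence $\psi=M\phi+o(1)$, where $\phi=\lambda M'\psi$ is bounded and $D\phi\to0$.

So $\phi$ concentrates on sites whose phases tend to $\pm x$. By non-resonance, the distances between these sites diverge, and only diagonal elements of $M^TQM$ contribute to $\langle\psi,Q\psi\rangle$. For reflection-invariant local $Q$, this gives

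$$\langle\psi,Q\psi\rangle=\|\phi\|^2\langle u,Q(x)u\rangle+o(1).$$

Taking $Q=1$ and then $Q=Q_y$, we obtain $\langle u,Q_yu\rangle\le C^2$ for all $y$. Thus $P_2\bar Vu=(H_0-E_2)\zeta$ for some $\zeta\in\ell^2$.

Let $\chi_L$ be the indicator of $[-L,L]$. The vectors $[H_0,\chi_L]\psi^B$ are bounded in $\ell^2$ and tend weakly to zero. Therefore

$$F_1\Gamma=\lim_{L\to\infty}\langle[H_0,\chi_L]\psi^B,\zeta\rangle=0,$$

a contradiction. ∎

## 4 Effective single-channel model

Fix small $\epsilon_0,\eta_0>0$ and set

$$R=[-\epsilon_0,\epsilon_0]\times[\eta_0,4\eta_0],\qquad R'=[-\epsilon_0,\epsilon_0]\times[2\eta_0,3\eta_0].$$

Working on $R$ amounts to applying an imaginary gauge field. This gaps out the delocalised band while keeping all kernels real.

### 4.1 Perturbative calculation of the poles

**Lemma 2.** *For small $\delta$ there is a real function $\xi$ on the ball $\|W\|_R\le\delta$ of real operators, of the form*

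$$\xi(W)=2x+\frac{W(x;0,0)+W(-x;0,0)}{\sin x}+\xi'(W), \tag{8}$$

*where $\xi'=o(\delta)$ has Lipschitz constant $o(1)$, with the following property. If*

$$|\xi(W)+m\alpha|_{\mathbb T}\ge\tfrac12\gamma_0(1+|m|)^{-18}\quad\text{for all }m, \tag{9}$$

*then $T_L(D+W)T_R=\tilde D$. Here $T_{L,R}=1+o(1)$ are real elements of $\mathcal A(R')$, and $\tilde D=\cos\theta-a_0-a_1\sin\theta$ has real zeros $x_\pm=\pm x+o(1)$ with $x_+-x_-=\xi$.*

*Proof.* Set $\delta_0=2\delta$, $\delta_{j+1}=\delta_j^{4/3}$ and $m_j=\delta_j^{-1/160}$. At step $j$ we have $D_j+W_j$, where $D_j$ has the stated form, with zeros $x^j_\pm$ and difference $\xi_j$.

Retain those $W$ for which $\xi_j$ obeys Eq. (9), with $\gamma_0/4$ in place of $\gamma_0/2$, for $|m|\le m_j$. On the retained set use the algebra norm $\sup+\,\delta\operatorname{Lip}$, and assume $\|W_j\|\le\delta_j$.

Write $W_j=\sum_mw_m(\theta)S^m$. For $0<|m|\le m_j$, choose $z_m\in\operatorname{span}\{1,\sin\theta\}$ equal to $w_m(\theta)/D_j(\theta+m\alpha)$ at $\theta=x^j_\pm$. Then

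$$z_m'=\frac{w_m-z_mD_j(\theta+m\alpha)}{D_j}$$

is analytic, and $w_mS^m=z_mS^mD_j+D_jz_m'S^m$. For $m=0$ write $w_0=d+D_jz_0'$ with $d\in\operatorname{span}\{1,\sin\theta\}$, and set $z_0=0$ and $D_{j+1}=D_j+d$. All these functions are real, so the simple zeros stay real.

Dividing out a real zero is a bounded operation for the weight $e^{\epsilon_0|j|}$, as one sees by expanding $(X^j-e^{ijx})/(X-e^{ix})$. The denominators obey $|D_j(x^j_\pm+m\alpha)|\ge c|m|^{-20}$. Hence $Z_L=\sum z_mS^m$ and $Z_R=\sum z'_mS^m$ have norm at most $Cm_j^{40}\delta_j$, including the Lipschitz part.

Now shrink the $\eta$ interval by $\eta_02^{-j-1}$ at each end. Then

$$(1-Z_L)(D_j+W_j)(1-Z_R)=D_{j+1}+W_{j+1},$$

$$\|W_{j+1}\|\le Cm_j^{80}\delta_j^2+e^{-m_j\eta_02^{-j-1}}\delta_j\le\delta_{j+1}.$$

The first step is defined on the whole ball and gives the linear term of Eq. (8). Each later increment $\xi_{j+1}-\xi_j$ has size $O(\delta_j)$ and Lipschitz constant $O(\delta_j/\delta)$. Extend these increments to the ball with the same bounds (McShane extension), and sum them to define $\xi$.

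On the retained set, $|\xi-\xi_j|\le C\delta_j\ll m_j^{-18}$. By induction, Eq. (9) therefore ensures that $W$ is retained at every step. The products of the factors $1-Z_{L,R}$ converge on $R'$. ∎

### 4.2 Derivation of the single-channel Green's function

Write $A_{ij}=P_iAP_j$. By the dual of Eq. (4), $A_{22}$ is invertible in $P_2\mathcal A(R)P_2$. Eliminating it gives

$$G\equiv A^{-1}=A_{22}^{-1}+(P_1-A_{22}^{-1}A_{21})(H_0-E_1+\Sigma)^{-1}(P_1-A_{12}A_{22}^{-1}),$$

$$\Sigma=-(E-E_1)P_1+g^2P_1YP_1-A_{12}A_{22}^{-1}A_{21}.$$

These inverses exist on the part of $R$ with $|\epsilon|\ge\epsilon_0/2$. There, Eq. (4) and the Woodbury identity give

$$(H_0-E_1+\Sigma)^{-1}=(1+B\Sigma)^{-1}\big[B+\lambda M(D+W)^{-1}M^T(1+\Sigma B)^{-1}\big],$$

where $W=\lambda M^T\Sigma(1+B\Sigma)^{-1}M$ is real and $O(\sqrt g)$ on all of $R$.

Apply Lemma 2 to this $W$. The last two terms of $\Sigma$, and their derivatives, are $O(g^2)$. Thus, in the sense of Lipschitz bounds,

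$$\xi=2x+O(\sqrt g),\qquad\partial_E\xi=-\frac{2\lambda}{\sin x}+o(1),\qquad\partial_\Omega\xi=O(g^2). \tag{10}$$

Call $(E,\Omega)\in\mathcal Q_g$ *good* if Eq. (9) holds both for $K$ and for the same construction applied to $\hat K$. At a good point,

$$G=B'+\lambda M_L\tilde D^{-1}M_R, \tag{11}$$

where the real elements $B',M_L,M_R$ of $\mathcal A(R')$ satisfy

$$M_L=P_1M+o(1),\quad M_R=M^TP_1+o(1),\quad P_2M_L=O(g),\quad M_RP_2=O(g). \tag{12}$$

The kernel of the last term in Eq. (11) is

$$\lambda\sum_l\frac{M_L(\theta;n,l)\,M_R(\theta;l,n')}{\tilde D(\theta+l\alpha)},$$

and its numerators decay as $e^{-\eta_0|l|}$. It is therefore analytic for $0<|\operatorname{Im}\theta|<\epsilon_0$.

For almost every real $\theta$ we have $|\tilde D(\theta+l\alpha)|\ge c_\theta(1+|l|)^{-2}$. At such phases $G$ has a real vertical limit, with

$$|G(\theta;n,n')|\le C_\theta(1+|n|+|n'|)^3e^{2\eta_0(n-n')}.$$

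The identities $AG=GA=1$ persist entrywise in this limit. They also hold for $G^T$, since $A^T=A$. Define $\Delta=G-G^T$. For a nearest-neighbour chain, the entries of $\Delta$ would be transfer matrix elements.

**Lemma 3.** *At a good point:*

*(a) For almost every $\theta$, $\Delta$ has rank at most two, and its column span contains every polynomially bounded solution of $A\psi=0$.*

*(b) Some entry of $\Delta$ is not integrable in $\theta$.*

*Proof.* (a) Let $\chi_\pm$ project on $n\ge0$ and $n<0$. For a solution $\psi$, the vector $f=A\chi_+\psi=-A\chi_-\psi$ decays at both ends. The bounds above give $\chi_+\psi=Gf$ and $\chi_-\psi=-G^Tf$, so $\psi=\Delta f$.

To bound the rank, take $\epsilon_0/2\le\operatorname{Im}\theta\le\epsilon_0$ and let $A$ act on sequences with $e^{-2\eta_0|n|}\psi_n\in\ell^2$. It has the bounded right inverse $G\chi_++G^T\chi_-$. By the same argument, its kernel is spanned by the columns of $\Delta$.

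At $g=0$, $E=E_1$, $\Omega=E_2-E_1$, the $P_1$ block cancels from $\Delta$. By the dual of Eq. (4), the $P_2$ block factors through the difference of the two one-sided inverses of $\frac12(S+S^{-1})-\cos k$. This difference is proportional to $\sin k(n-n')$ and has rank two.

The kernel dimension of a surjective operator is stable under small perturbations. Hence all $3\times3$ minors of $\Delta$ vanish for small $g$. Analytic continuation and vertical limits carry this to almost every real $\theta$.

(b) The residue of $\Delta$ at $x_+$ is a nonzero multiple of $rq^T-qr^T$, where

$$r_n=M_L(x_+;n,0),\qquad q_n=M_R(x_+;0,n).$$

The other poles $x_\pm-l\alpha$ lie at distance at least $c(1+|l|)^{-18}$ from $x_+$. We may thus take the residue of $AG=1$, which gives $A(x_+)r=0$.

By Eq. (12), $r$ and $q$ tend entrywise to $u$. For $n\le0$, both $r_n$ and $(P_2r)_n/g$ are $O(e^{-3\eta_0|n|})$. The same holds for $q$ when $n\ge0$. If $r$ and $q$ were parallel, $r$ would be an $\ell^2$ eigenvector with $\|r\|\ge1/2$ and $\|P_2r\|=O(g)$. Lemma 1 forbids this, so some entry has a nonzero residue.

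Remove an interval of length $c\,e^{-\eta_0|l|/2}$ around each other pole, with $c$ small. The remaining set has density one at $x_+$. On it, near $x_+$, this entry equals a nonzero multiple of $(\theta-x_+)^{-1}$ plus a bounded function. It is therefore not integrable. ∎

The pole in (b) is the Fano transmission zero.

### 4.3 Absence of localised and delocalised states

**Lemma 4.** *At a good point, let $\rho(\theta;n,n')$ be a measurable, real, positive semidefinite kernel with*

$$A\rho=0,\qquad\rho(\theta+\alpha;n,n')=\rho(\theta;n+1,n'+1),\qquad\int\rho(\theta;0,0)\,d\theta<\infty.$$

*Then $\rho$ has rank at most one almost everywhere. The same holds for $\hat A$.*

*Proof.* By the ergodic theorem, $\rho_{nn}=o(|n|)$ almost surely. Lemma 3(a) thus applies to the columns of $\rho$. Its rank is at most two, and is almost surely constant by ergodicity.

Suppose the rank is two, and write $\rho=aa^T+bb^T$. Then $a,b$ span the columns of the antisymmetric kernel $\Delta$, so $\Delta=c(\theta)(ab^T-ba^T)$. Hence

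$$\Delta_{nn'}^2=c(\theta)^2\,(\rho_{nn}\rho_{n'n'}-\rho_{nn'}^2).$$

Covariance makes $c^2$ invariant under $\theta\to\theta+\alpha$, and therefore constant. Every entry obeys $|\Delta_{nn'}|\le|c|\sqrt{\rho_{nn}\rho_{n'n'}}$ and is integrable, contradicting Lemma 3(b). ∎

*No localised states.* Let $2\theta\notin\alpha\mathbb Z+2\pi\mathbb Z$, and suppose $\psi\in\ell^2$ is an eigenvector of $K(\theta)$ at a good energy. With $\hat\psi(p)=\sum\psi_ne^{-inp}$, the sequence

$$\phi_j(p)=e^{-ij\theta}\hat\psi(p+j\alpha)$$

is a nonzero solution of $\hat A(p)\phi=0$ for almost every $p$. The kernel $\operatorname{Re}\phi\phi^\dagger$ satisfies the hypotheses of Lemma 4. Hence $\bar\phi(p)=t(p)\phi(p)$ with $|t|=1$.

Shifting $j$ gives $t(p+\alpha)=e^{-2i\theta}t(p)$. The Fourier series of $t$ then forces $2\theta\in\alpha\mathbb Z+2\pi\mathbb Z$, a contradiction.

*No delocalised states.* Fix $\Omega$, and let $\rho_E(\theta)$ be the density of the absolutely continuous part of the matrix spectral measure of $K(\theta)$. For almost every good $E$, it satisfies the hypotheses of Lemma 4, with integrability following from Fubini's theorem. Its rank is the absolutely continuous multiplicity, which is thus at most one.

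Cutting the chain in two is a trace-class perturbation. By the Kato-Rosenblum theorem, the multiplicity is the sum $m_+(E,\theta)+m_-(E,\theta)$ of the half-line multiplicities. Moving the cut changes neither term, so by ergodicity both are almost surely independent of $\theta$. Reflection exchanges them. The multiplicity is therefore even, and so it vanishes.

We conclude that, for every $\Omega$ and almost every $\theta$, the spectrum at good energies is purely singular continuous.

### 4.4 Scaling of the weight of exceptional quasienergies

It remains to show that the good energies carry states. Smallness of the bad set is not enough, because $N_\Omega$ may be singular and could concentrate there.

Suppose Eq. (9) fails at order $m$. Non-resonance of $2x$ and Eq. (10) require $|m|\ge cg^{-1/4}$. They also confine the failure to a strip

$$|E-e_m(\Omega)|\le d_m=C|m|^{-18},\qquad e_m'=O(g^2).$$

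Choose a smooth nondecreasing $\varphi$ with $0\le\varphi\le4d_m$, with $\varphi'\ge1$ on $[-d_m,d_m]$, and with $\varphi'=0$ outside $[-2d_m,2d_m]$. Then

$$\frac{d}{d\Omega}\tau[\varphi(K-e_m)]=\tau\big[\varphi'(K-e_m)(-P_2+O(g^2))\big]\le-g^2\,\tau[\varphi'(K-e_m)].$$

The inequality is Lemma 1 with large $C$, which applies because $d_m\ll g^2$. Integrating over $\Omega$, the strip has weight at most $4d_m/g^2$ in the measure $N_\Omega(dE)\,d\Omega$.

The dual strips are $|E+\Omega-\hat e_m(\Omega)|\le d_m$. They obey the same bound, with $P_1$ replacing $-P_2$. Summing over $m$, the bad part of $\mathcal Q_g$ has weight

$$O(g^{17/4-2})\le g^2. \tag{13}$$

To finish, label pairs by $(E,\Omega)=(E_1,E_2-E_1)$. Let $\mathcal G^{(i)}\subset\mathcal G$ consist of those with $\Omega\in J$ for which all the preceding estimates hold whenever $g<1/i$. These sets increase and exhaust the pairs with $\Omega\in J$.

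Let $n_i(\Omega)$ be the weight that the density of states of $K_0$ gives to the $\Omega$ section of the closure of $\mathcal G^{(i)}$. Then $\lim_in_i\ge n_{\rm res}$. Since $\|K-K_0\|\le Cg$, the min-max principle shows that $N_\Omega$ gives weight at least $n_i(\Omega)$ to the closed $Cg$ neighbourhood of that section.

These neighbourhoods are covered by $O(1/g)$ squares $\mathcal Q_g$ centred in $\mathcal G^{(i)}$. By Eq. (13) and Section 4.3,

$$\int_J\max\{n_i-n_{\rm sc},0\}\,d\Omega=O(g).$$

Letting $g\to0$ and then $i\to\infty$ proves Theorem 1. The perturbation $Y_0$ entered only through its norm. ∎

## 5 Wavepacket dynamics

By the RAGE theorem, a wavepacket in the critical subspace leaves every finite region in time average. It nevertheless has zero velocity. If $\hat n(t)$ is the position operator at stroboscopic times, then

$$\int\big\|(\hat n(t)-\hat n)\,\Pi_{\rm sc}|0\rangle\big\|^2\,d\theta=o(t^2). \tag{14}$$

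This is consistent with the slow spreading observed in Ref. [1].

To prove Eq. (14) we may work with $K$, since the conjugation in Eq. (7) changes $\hat n$ by a bounded operator. By the mean ergodic theorem, the time average of $i[K,\hat n]$ converges in $L^2(\tau)$ to a bounded operator $v_\infty$ commuting with $K$. Covariance gives

$$\tau(\Pi_{\rm sc}v_\infty^2)=\tau(\Pi_{\rm sc}v_\infty\,i[K,\hat n])=\int\operatorname{Tr}(\Pi_{\rm sc}v_\infty\mathcal J)\,\frac{d\theta}{2\pi},$$

where the current $\mathcal J=i[K,\chi_+]$ is trace class.

The last trace vanishes, by an argument in the spirit of Carey and Pincus [18]. By approximation, we may replace $\Pi_{\rm sc}$ by the spectral projector of a compact null set. Cover this set by finitely many disjoint intervals $I_i$ of total length $\delta$, and split its projector accordingly into pieces $\Pi_i$. The commutator form of $\mathcal J$ gives $\|\Pi_i\mathcal J\Pi_i\|\le|I_i|$. For any operator $\mathcal J_r$ of rank $r$, it follows that

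$$\sum_i\|\Pi_i\mathcal J\Pi_i\|_1\le r\delta+\|\mathcal J-\mathcal J_r\|_1.$$

Since $v_\infty$ commutes with each $\Pi_i$, taking $\delta\to0$ and then $r\to\infty$ proves the claim.

## 6 Conclusion

Resonant hybridisation of a localised and a delocalised band produces a critical band in the thermodynamic limit. It is protected by time reversal and reflection, and its weight does not vanish with the drive. The proof is unchanged for finitely many orbitals per site. It therefore also applies to static ladders of the form (7), with $\Omega$ acting as a detuning between the legs.

The result has three limitations. First, we have proved singular continuity and sub-ballistic escape, but not the scaling of the inverse participation ratios, so the value $D\simeq1/2$ of Ref. [1] remains a numerical finding. Second, our threshold for $g$ is not explicit, and we do not claim that it reaches the amplitude used there. Third, small sets of frequencies and quasienergies are excluded. Whether these host narrow localised or ballistic minibands is an open question.

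## A Regular energies of the generalised Aubry-André chain

For the chain (6), introduced in Ref. [19], write

$$H_0-E=h+cw,\qquad h=S+S^{-1}-b,\qquad w=(1-\mu\cos\theta)^{-1}.$$

In the appendices $c=2/\mu=-10/3$, $b=E+c$ and $\cosh a=1/|\mu|$. We use three known results.

(i) For operators of this form, with $E$ in the spectrum and $\operatorname{Im}\theta=y\in[0,a)$, the Lyapunov exponent is [20,21]

$$L(y)=\max\{0,\ y-a+\operatorname{arccosh}\max(1,|b|/2)\}.$$

The energy is subcritical when $|\mu b|<2$, and the spectrum there is purely absolutely continuous.

(ii) For Diophantine $\alpha$, a subcritical cocycle with $2\pi N((-\infty,E])$ non-resonant is analytically reducible to a constant rotation [21,22].

(iii) The part of the spectrum where $L(y)$ has initial slope one is nowhere dense [16].

The spectrum lies in $[-7,3.25]$ and reaches down to at least $-5$, the minimum of the potential. Its midpoint is therefore negative. By (iii) there are gaps arbitrarily near the midpoint, which proves part 1 of Theorem 2.

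*Delocalised energies.* The integrated density of states is uniformly distributed under $N$, so (ii) applies to $N$-almost every $E>0$. It gives Bloch waves $e^{\pm ikn}f_\pm(\theta+n\alpha)$, with $f_\pm$ analytic, $2k$ non-resonant, and constant Wronskian $\omega\ne0$. Variation of constants gives, for $\eta\ne0$,

$$(H_0-E)^{-1}=\omega^{-1}\sum_{s=\pm}s\,e^{isk}f_s\,(S-e^{isk})^{-1}f_{-s}.$$

Its dual has the form

$$\sum_sL_s(X-e^{isk})^{-1}R_s, \tag{15}$$

with $L_s,R_s$ local and nonzero rank-one residues at $\theta=\pm k$.

The residues are real symmetric kernels related by reflection. They therefore coincide with those of $\lambda MD^{-1}M^T$ for suitable $u$ and $\lambda$. Dividing $L_s$ on the right and $R_s$ on the left by $X-e^{isk}$, with remainder, shows that the residues determine Eq. (15) up to a local operator. This proves Eq. (4) for $\hat H_0$.

*Localised energies.* For $E<0$ we have $|\mu b|>2$, so $h$ has a local inverse and

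$$H_0-E=h\,\Xi\,w,\qquad\Xi=w^{-1}+ch^{-1}.$$

The operator $-2\hat\Xi/\mu$ has the original form, with parameters $(\mu',b',c')=(2/b,\,2/\mu,\,2c/(\mu b))$. It is subcritical, since $|\mu'b'|=4/|\mu b|<2$.

The operators $h+cw$ and $-\Xi/c$ are the two Schur complements of

$$\begin{pmatrix}h&1\\1&-(cw)^{-1}\end{pmatrix},$$

whose diagonal blocks are positive. By Sylvester's law of inertia, their negative spectral projectors have equal trace $\tau$. So (ii) applies to $\hat\Xi$ for $N$-almost every $E<0$. Hence $\Xi^{-1}$, and with it $(H_0-E)^{-1}$, has the form (15). This proves part 2.

## B Non-vanishing of the golden-rule matrix element

Fix a regular $E_2>4/3$, so that $|b|<2$ at this energy. Write $f(\theta)=\sum_j\hat u_je^{ij\theta}$. We continue the condition $\Gamma=0$ analytically in $E_1$, and show that it fails as $E_1\to-\infty$.

*Step 1: $\hat u$ decays at every rate $y<a$.* By (i), the transfer matrix element

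$$s_n(\theta)=e^{ikn}f(\theta+n\alpha)f(-\theta)-e^{-ikn}f(-\theta-n\alpha)f(\theta)$$

is bounded by $e^{o(n)}$ for $|\operatorname{Im}\theta|\le y$. Its $j$th Fourier coefficient therefore satisfies

$$\Big|\sum_l\hat u_l\big(e^{in(k+l\alpha)}\hat u_{l-j}-e^{-in(k+l\alpha)}\hat u_{l+j}\big)\Big|\le e^{o(n)-y|j|}.$$

Choose $l_0$ with $\hat u_{l_0}\ne0$. Take the Lagrange polynomial on the nodes $e^{\pm i(k+l\alpha)}$, $|l|\le C|j|$, which selects $e^{i(k+l_0\alpha)}$. It is bounded by $e^{o(j)}$ on the unit circle, by the standard estimates on sine products for Diophantine $\alpha$ and non-resonant $2k$ [23]. Summing over $n$ against its coefficients gives

$$|\hat u_{l_0}\hat u_{l_0-j}|\le e^{o(j)}\Big(e^{-y|j|}+\sum_{|l|>C|j|}|\hat u_l|\Big).$$

Taking $C$ large proves the claim.

*Step 2: reformulation.* Since $v=(w-1)/\mu$ and $\langle\psi^B,u\rangle=0$, we have $\mu\Gamma=\sum_j\hat u_j\phi_j$ with $\phi=\Phi wu$. This sequence and its complex conjugate are independent solutions of the three-term recurrence $\hat\Xi(k)\phi=0$. Thus $\Gamma=0$ exactly when

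$$\sum_j\hat u_j\phi_j=0\quad\text{for every solution of }\hat\Xi(k)\phi=0. \tag{16}$$

We now regard the energy $E$ in $\Xi$ as a free parameter.

*Step 3: analyticity.* Let $\hat L(E)$ be the Lyapunov exponent of the recurrence. The Thouless formula gives

$$\hat L-a=\tau(\log|\Xi|)-\tau(\log w^{-1}),\qquad\tau(\log w^{-1})=\log0.9.$$

For $E\le-7$ we have $0\le\Xi<w^{-1}$, so $\hat L<a$. For $-7\le E\le0$ put $t=|c|/\sqrt{b^2-4}\in[0.32,1.25]$. Then

$$\tau(\Xi^2)=1+\frac{\mu^2}2-2t+\frac{t^2|b|}{\sqrt{b^2-4}}\le1.18-2t+1.25t^2<0.67<0.9^2.$$

Jensen's inequality again gives $\hat L<a$.

By upper semicontinuity and unique ergodicity, solutions grow at a rate below $a$ locally uniformly in a complex neighbourhood of $(-\infty,0]$. By Step 1, the sum in Eq. (16), evaluated on the two fundamental solutions, is analytic there. If Eq. (16) held at infinitely many points of $[-7,0]$, it would hold for all $E\le0$.

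*Step 4: failure as $E\to-\infty$.* The dual potential $c/(2\cos p-b)$ is $O(1/|b|)$ for $|\operatorname{Im}p|\le\frac12\log|b|+1$. Solve the Riccati equation for $\phi_{j+1}/\phi_j$ by contraction, and then the cohomological equation for its logarithm. This gives solutions

$$\phi^\pm_j=e^{\pm ij\zeta}\sum_n\beta_ne^{\pm in(k+j\alpha)},\qquad|\beta_n-\delta_{n0}|\le C|b|^{-1-|n|/2},$$

where $\operatorname{Re}\zeta=\pi$, $|\operatorname{Im}\zeta|<a$ and $1-\mu\cos\zeta=|c/b|+O(b^{-2})$.

For these solutions, Eq. (16) reads

$$\sum_n\beta_n\,e^{\pm ink}f(\pm(\zeta+n\alpha))=0.$$

These are pairings of $\beta$ with two independent Bloch waves at the complex phase $\zeta$. Hence $\sum\beta_n\psi_n=0$ for every solution of $H_0(\zeta)\psi=E_2\psi$.

Take $\psi_0=1$ and $\psi_1=0$. We have $|w(\zeta)|\le C|b|$, and $|w(\zeta+l\alpha)|\le C/|l\alpha|_{\mathbb T}$ for $l\ne0$. The sine-product estimate gives $|\psi_n|\le|b|\,C^{|n|}$. Therefore

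$$\sum_n\beta_n\psi_n=1+O(|b|^{-1/2})\ne0.$$

This contradiction proves part 3.

Finally, for the golden mean two adjacent sites can have phases $\pm\pi(2-\kappa)$. Their symmetric superposition has energy $1+2v(\pi(2-\kappa))>1.5$. The top of the spectrum thus lies above $4/3$. By absolute continuity, regular energies have positive Lebesgue measure in every neighbourhood of the top, while every neighbourhood of the bottom has positive $N$ measure. Fubini's theorem gives $\int_{\Omega_b-\delta}^{\Omega_b}n_{\rm res}\,d\Omega>0$. ∎
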